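\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\begin{center}
{\Large Almost sure $\mathrm{Sine}_\beta$ statistics and eigenvector shapes
for Schr\"odinger operators with stationary potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.} We prove that the eigenvalues of the discrete Schr\"odinger
operator with potential $X_k/\sqrt{k}$ have $\mathrm{Sine}_\beta$ local
statistics whenever $(X_k)$ is a regular stationary ergodic sequence with
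finite variance. The parameter $\beta$ is an explicit function of the energy
and of the spectral density of the sequence. The statistics are taken around a
uniformly chosen point of the spectrum, and they converge for almost every
individual realization of the potential. We assume no mixing rate, no higher
moment and no smoothness of the spectral density. For the potential
$X_k/\sqrt n$ the limit is the point process of Kritchevski, Valk\'o and
Vir\'ag. In both models a typical eigenvector has the shape found by Rifkind
and Vir\'ag, up to a time change. The examples include all finite valued
observables of $K$-systems, linear processes with long memory and functions of
Markov chains.

\bigskip

\section{Introduction}

The Schr\"odinger operator on $\{1,\dots,n\}$ with potential $(v_k)$ is the
matrix $H_n$ given by
\begin{equation}
(H_n\psi)_k=\psi_{k-1}+\psi_{k+1}+v_k\psi_k,\qquad \psi_0=\psi_{n+1}=0.
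\label{H}
\end{equation}
Its eigenvalues are locally equally spaced when the potential is very weak,
and they have Poisson statistics in the localized regime of the Anderson
model. The transition is described by two critical models,
\[
v_k=X_k/\sqrt n\quad\text{(vanishing)}\qquad\text{and}\qquad
v_k=X_k/\sqrt k\quad\text{(decaying)}.
\]

Kritchevski, Valk\'o and Vir\'ag (2012) treated independent centered variables
$X_k$ with a common variance and bounded third moments. In the vanishing model
they obtained a new point process, whose stationary version is denoted by
$\mathrm{Sch}^*_\tau$. In the decaying model they obtained
$\mathrm{Sine}_\beta$, the bulk limit of the beta ensembles of random matrix
theory. Rifkind and Vir\'ag (2018) found the limiting shape of a uniformly
chosen eigenvector in the vanishing model, and they expected this shape to be
universal for critical one-dimensional operators.

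We study the universality of these limits with respect to the dependence
between the variables. This is the question that arises when the potential has
long memory or is read along an orbit of a dynamical system. The classical
diffusion approximations, such as that of Papanicolaou and Kohler (1974),
require a rate of mixing. Without a rate, $n^{-1/2}(X_1+\dots+X_n)$ need not be
tight, and the spectral density may be unbounded on every interval.

Our main result is that no rate is needed. Let $(X_k)$ be stationary, ergodic,
square integrable and adapted, with spectral density $f$, and let
$E(X_0|\cF_{-\infty})=0$. We show that, for almost every realization, the
eigenvalues seen from the energy $2\cos\theta$, with $\theta$ drawn uniformly,
converge in distribution to $\mathrm{Sch}^*_{\tau(\theta)}$ in the vanishing
model and to $\mathrm{Sine}_{\beta(\theta)}$ in the decaying model, where
\[
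\tau(\theta)=\frac{2\pi f(2\theta)}{\sin^2\theta},\qquad
\beta(\theta)=\frac{8}{\tau(\theta)}.
\]
The empirical distribution of the shapes of the eigenvectors also converges
almost surely. We know of no earlier almost sure statement of this kind for
these models, even with independent variables. On the other hand, the
eigenvalue theorems for independent variables hold at each fixed bulk energy.
At a fixed energy we obtain the $\mathrm{Sine}_\beta$ limit only in Lebesgue
measure, and we do not decide whether it holds almost everywhere.

We split the potential into a part which admits a martingale approximation and
a remainder which is only small in $L_2$. The remainder is controlled by a
deterministic Bessel inequality for the solutions of the perturbed equation.
The martingale terms, once integrated over the energy, are small enough for the
Borel--Cantelli lemma. This gives the law of the differences of Pr\"ufer
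phases. To locate the eigenvalues one also needs the phase itself, which
contains the uncontrolled partial sums of the potential. We identify its law
by an ergodic argument in the energy variable.

Section 2 contains the assumptions and the construction of the limits. The
eigenvalues are treated in Section 3 and the eigenvectors in Section 4.
Section 5 gives examples. Five lemmas used in the proofs are collected in
Section 6.

The $\mathrm{Sine}_\beta$ process was constructed by Valk\'o and Vir\'ag (2009)
and by Killip and Stoiciu (2009), who obtained it from CMV matrices with
independent decaying coefficients. The closest results with dependence are
those of Kotani and Nakano (2014) and Nakano (2014, 2022). They concern
continuum operators whose potential is a smooth function of a Brownian motion
on a compact manifold, hence exponentially mixing. Dumaz and Labb\'e (2023)
treated white noise, and Han (2026) interpolated between the two models for
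independent variables. Our regularity condition is the one under which
Peligrad and Wu (2010) proved the central limit theorem for Fourier transforms
at almost every frequency. Fixing the realization and drawing the frequency at
random goes back to Salem and Zygmund (1954).

\section{Preliminaries}

\textbf{Stationary potentials}

\bigskip

Let $\mathsf S$ be an invertible ergodic transformation of a standard
probability space, and let $\cF_k=\mathsf S^{-k}\cF_0$ be an increasing
filtration, with $\cF_{-\infty}=\cap_k\cF_k$. A stationary sequence is one of
the form $A_k=A_0\circ\mathsf S^k$. Throughout, $(X_k)$ is real, stationary,
adapted and square integrable, and
\begin{equation}
\text{the sequence }E(X_k|\cF_{-\infty})\text{ has a singular spectral measure.}
\label{reg}
\end{equation}
This holds, in particular, if $E(X_0|\cF_{-\infty})$ is constant. The spectral
measure of $(X_k)$ is the measure on $\mathbb R/2\pi\mathbb Z$ with Fourier
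coefficients $E(X_kX_0)$, and $f$ is the density of its absolutely continuous
part. In (\ref{H}) we take
\begin{equation}
v_k=a_kX_k/\sqrt n,\qquad a_k=a(k/n), \label{pot}
\end{equation}
where $a:(0,1]\to\mathbb R$ has bounded variation on $[\delta,1]$ for each
$\delta>0$. The two critical models are $a=1$ and $a(t)=t^{-1/2}$.

For $\theta\in(0,\pi)$ we write
\[
c=c(\theta)=\frac1{2\sin\theta},\qquad z=e^{-2i\theta}.
\]
For real stationary sequences $A,B$ in $L_2$, put
\[
\mathcal C_{A,B}(\theta)=\tfrac12E(A_0B_0)+\lim_{r\uparrow1}\sum_{j\ge1}(rz)^jE(A_jB_0).
\]
This is the boundary value of the Herglotz integral of the cross-spectral
measure, whose total variation is at most $\|A_0\|_2\|B_0\|_2$. By the theorems
of Fatou and Kolmogorov it exists almost everywhere,
$\re\mathcal C_{X,X}=\pi f(2\theta)$, and
\begin{equation}
|\{\theta:|\mathcal C_{A,B}(\theta)|>s\}|\le C\|A_0\|_2\|B_0\|_2/s. \label{weak}
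\end{equation}
We set
\[
\gamma(\theta)=c^2\,\mathcal C_{X,X}(\theta),\qquad
\tau(\theta)=8\re\gamma(\theta)=2\pi f(2\theta)/\sin^2\theta .
\]

\bigskip

\textbf{The limiting processes}

\bigskip

Let $Z$ be a complex Brownian motion with $E|Z_t|^2=t$, and let $\tau\ge0$.
Consider the equations, indexed by $\lambda\in\mathbb R$,
\begin{align}
d\Psi_t(\lambda)&=\lambda\,dt+\sqrt\tau\,a(t)\im\big[(e^{-i\Psi_t(\lambda)}-1)\,dZ_t\big],
\label{psi}\\
d\rho_t(\lambda)&=\tfrac14\tau a(t)^2dt+\sqrt\tau\,a(t)\re\big[e^{-i\Psi_t(\lambda)}\,dZ_t\big].
\label{rho}
\end{align}
The additive constant in $\rho$ is fixed by $\rho_1=0$. The law of
$\rho(\lambda)$ does not depend on $\lambda$, and $Ee^{\rho_s-\rho_t}=1$ for
$s\le t$.

We start (\ref{psi}) at time $0$ as in Killip and Stoiciu (2009). Two solutions
on $[\delta,1]$ with the same $\lambda$ do not cross, and their difference is a
martingale. Their $L_1$ distance is therefore constant in time. The solution
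$\Psi^\delta$ which vanishes at time $\delta$ has the sign of $\lambda$ and
mean $\lambda(t-\delta)$. Hence, as $\delta\to0$, it converges in $L_1$ to a
solution $\Psi$ on $(0,1]$, with $E|\Psi_t(\lambda)|=|\lambda|t$. Any solution
$\Psi^*$ on $[\delta,1]$ satisfies
\begin{equation}
E|\Psi^*_t(\lambda)-\Psi_t(\lambda)|\le E|\Psi^*_\delta(\lambda)|+|\lambda|\delta,
\qquad t\ge\delta. \label{stab}
\end{equation}
When the right side tends to $0$, Doob's inequality shows that the
corresponding $\rho^*$ tends to $\rho$ in probability, locally uniformly on
$(0,1]$.

Differentiating (\ref{psi}) in $\lambda$ gives
$\partial_\lambda\Psi_t^\delta=\int_\delta^t\exp(\rho^\delta_s-\rho^\delta_t)ds$.
The integrands have mean $1$ and converge in probability to variables of mean
$1$, so they converge in $L_1$. We obtain
\begin{equation}
\Psi_t(\lambda)=\int_0^\lambda\int_0^te^{\rho_s(\lambda')-\rho_t(\lambda')}\,ds\,d\lambda'.
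\label{ac}
\end{equation}
Thus $\Psi_t$ is continuous and strictly increasing. With $\vartheta$ uniform
on $\mathbb R/2\pi\mathbb Z$ and independent of $Z$, define
\[
\Xi_{\tau,a}=\{\lambda:\vartheta+\Psi_1(\lambda)\in2\pi\mathbb Z\}.
\]
For $a=1$ this is $\mathrm{Sch}^*_\tau$. For $a(t)=t^{-1/2}$, (\ref{psi}) is the
equation of Killip and Stoiciu. Their coefficient $2/\sqrt{\beta t}$ multiplies
a complex Brownian motion of variance $2t$, so $\beta=8/\tau$. Their process is
$\mathrm{Sine}_\beta$; see Nakano (2014) or Section 8 of Valk\'o and Vir\'ag
(2017). For $\tau=0$ we get a uniform translate of $2\pi\mathbb Z$, which we
denote by $\mathrm{Sine}_\infty$.

\bigskip

\textbf{Pr\"ufer variables}

\bigskip

For a real solution of $\psi_{k+1}+\psi_{k-1}+v_k\psi_k=2\psi_k\cos\theta$, put
$w_k=\psi_{k+1}-e^{-i\theta}\psi_k$. Then $\im w_k=\psi_k\sin\theta$ and, with
$y_k=cv_k$,
\begin{equation}
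w_k=(1+iy_k)e^{i\theta}w_{k-1}-iy_ke^{-i\theta}\bar w_{k-1}. \label{w}
\end{equation}
Let $T_k(\theta)$ be the real linear map $w_0\mapsto w_k$. It has determinant
$1$. As in Christ and Kiselev (1998), we shall factor out the phase
\[
\Phi_k(\theta)=k\theta+y_1+\dots+y_k .
\]

The Dirichlet solution is the one with $\psi_0=0$ and $\psi_1=1$. For this
solution let $\varphi_k(\theta)=2\arg(e^{i\theta}w_k)$, chosen continuous in
$\theta$. Then $\varphi_k\in2\pi\mathbb Z$ exactly when $\psi_{k+1}=0$. For
$k=n$ this means that $2\cos\theta$ is an eigenvalue. The Christoffel--Darboux
formula gives
\[
\tfrac12|w_k|^2\varphi_k'=2\sin^2\theta\sum_{j\le k}\psi_j^2
+\psi_{k+1}(\psi_{k+1}-\psi_k\cos\theta).
\]
So $\varphi_k$ crosses $2\pi\mathbb Z$ only upwards, and it does so at most $k$
times. On a compact subinterval of $(0,\pi)$ it follows that, for every
potential,
\begin{equation}
\varphi_k'\ge-C,\qquad\int|\varphi_k'|\,d\theta\le2\pi k+C. \label{var}
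\end{equation}

\section{Results and proofs}

Write the eigenvalues of $H_n$ in $(-2,2)$ as $2\cos\theta_{n,j}$, with
$\theta_{n,j}\in(0,\pi)$, and let
\[
\Xi_n(\theta)=\{2n(\theta_{n,j}-\theta)\}_j .
\]
Point configurations carry the vague topology.

\begin{theorem}
\label{main}Assume (\ref{reg}) and (\ref{pot}). With probability one, for every
$h\in L_1(0,\pi)$ and every bounded continuous $F$,
\[
\int_0^\pi h(\theta)F(\Xi_n(\theta))\,d\theta\rightarrow
\int_0^\pi h(\theta)\,EF(\Xi_{\tau(\theta),a})\,d\theta .
\]
In particular, the limit is $\mathrm{Sine}_{8/\tau(\theta)}$ for
$v_k=X_k/\sqrt k$, and $\mathrm{Sch}^*_{\tau(\theta)}$ for $v_k=X_k/\sqrt n$.
\end{theorem}

\begin{corollary}
\label{fixed}Assume also that $\int_0^1a^2dt=\infty$, as in the decaying model.
Then, for every bounded continuous $F$, we have
$EF(\Xi_n(\theta))\to EF(\Xi_{\tau(\theta),a})$ in Lebesgue measure on
$\{\tau>0\}$.
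\end{corollary}

\textbf{Proof of Theorem \ref{main}.} We first remove the potential from the
initial $\delta n$ sites and find the limit of the transfer maps for a fixed
realization. We then let $\delta\to0$ to obtain the differences of phases.
Finally we identify the phase itself.

It is enough to work on a compact interval $\Theta\subset(0,\pi)$. Unless we
say otherwise, the realization of $(X_k)$ is fixed, and the words law, tight
and in measure refer to a uniform $\theta\in\Theta$. We write
$\theta_\lambda=\theta+\lambda/(2n)$. To define everything for all real
$\lambda$, we continue the functions of $\theta$ as constants outside a
slightly larger interval. Spaces of continuous functions of $\lambda$ carry the
topology of locally uniform convergence. Since the law of $\theta$ does not
depend on $n$, in weak limits we may use bounded test functions which are only
measurable in $\theta$.

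\bigskip

\textbf{The transfer maps for a fixed realization}

\bigskip

Let $\mathfrak m$ be a finite measure on $[0,1]$, the sum of Lebesgue measure
and an atom at each rational point. We regard
\[
Q_n(\lambda,t)=e^{-i\Phi_{\lfloor nt\rfloor}(\theta)}\,T_{\lfloor nt\rfloor}(\theta_\lambda)
\]
as a matrix valued element of $C(\mathbb R;L_2(\mathfrak m))$. Let
$Q^\theta(\lambda,t)$ be the real linear map $u_0\mapsto u_t$ defined by
\begin{equation}
du=\big(\tfrac i2\lambda+\gamma(\theta)a^2\big)u\,dt
+\tfrac12\sqrt{\tau(\theta)}\,a\,\bar u\,dZ . \label{Q}
\end{equation}

\begin{proposition}
\label{prop}Let $a$ have bounded variation on $[0,1]$ and vanish on
$[0,\delta]$, with $\delta$ rational. Let $\eta_n(\theta)$ be jointly
measurable random elements of a Polish space, which are
$\cF_{\lfloor\delta n\rfloor}$-measurable. With probability one, $(Q_n)$ is
tight, and in every limit point of the laws of $(\theta,\eta_n,Q_n)$ the
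conditional law of the last coordinate, given the first two, is the law of
$Q^\theta$.
\end{proposition}

Proof. \emph{Step 1: tightness.} By the ergodic theorem, almost surely and
uniformly in $l\le k\le n$,
\[
\sum_{l<j\le k}v_j^2\le C(k-l)/n+o(1).
\]
So $\max_j|v_j|\to0$, $\sum_j|v_j|\le C\sqrt n$, and Lemma \ref{bessel} applies
for large $n$.

Fix a rational $\lambda$ and $w_0\in\{1,i\}$. In this proof $y_k,w_k,\Phi_k$ are
evaluated at $\theta_\lambda$, while $c$ and $z$ are evaluated at $\theta$. Put
\[
u_k=e^{-i\Phi_k}w_k,\qquad\zeta_k=e^{-2i(\Phi_{k-1}+\theta_\lambda)},\qquad
b_k=\zeta_{k+1}\bar u_k ,
\]
and $u(t)=u_{\lfloor nt\rfloor}$. We have
\begin{equation}
\Phi_k(\theta_\lambda)-\Phi_k(\theta)=\lambda k/(2n)+O(n^{-1/2}), \label{gauge}
\end{equation}
so that $Q_n(\lambda,t)w_0=e^{i\lambda t/2+o(1)}u(t)$. Relation (\ref{w}) becomes
$u_k=e^{-iy_k}[(1+iy_k)u_{k-1}-iy_kb_{k-1}]$. Since
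$\zeta_{k+1}=ze^{-i\lambda/n}e^{-2iy_k}\zeta_k$, expansion in $y_k$ gives
\begin{align}
u_k-u_{k-1}&=-iy_kb_{k-1}+y_k^2(\tfrac12u_{k-1}-b_{k-1})+O(|y_k|^3|u_{k-1}|),
\label{du}\\
b_k-zb_{k-1}&=izy_k(u_{k-1}-2b_{k-1})+O\big((y_k^2+n^{-1})|u_{k-1}|\big).
\label{db}
\end{align}

For a function $g$ on $\Theta$ let
$\|g\|_*^2=\int_\Theta|g|^2\|T_n(\theta_\lambda)\|^{-2}d\theta$. By the first
inequality of Lemma \ref{bessel}, functions which are bounded, or small, in
this norm are bounded, or small, in measure. By the second inequality,
\begin{equation}
\Big\|\sum_kg_kb_k\Big\|_*^2\le C\sum_k|g_k|^2 \label{B}
\end{equation}
for all numbers $g_k$. Using (\ref{B}) for the linear term of (\ref{du}), and the
triangle inequality for the other terms, we get
\begin{equation}
\|u_k\|_*\le C,\qquad\|u_k-u_l\|_*^2\le C\frac{k-l}n+o(1),\qquad
\big\|\max_k|u_k|\big\|_*^2\le C\sqrt n . \label{apriori}
\end{equation}
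The last bound comes from $\max_k|u_k|^2\le1+C\sum_k|v_k||u_{k-1}|^2$.

Given $N$, let $k'$ be the largest of the integers $\lfloor jn/N\rfloor$ which
does not exceed $k$. If the weights $\pi_k\ge0$ do not depend on $\theta$ and
have a bounded sum, then (\ref{apriori}) implies
\begin{equation}
\sum_k\pi_k|u_k-u_{k'}|^2\to0\quad\text{in measure, as }n\to\infty
\text{ and then }N\to\infty. \label{step}
\end{equation}
Hence $u(\cdot)$ is tight in $L_2(\mathfrak m)$.

Equicontinuity in $\lambda$ follows by variation of constants, as in Avila,
Last and Simon (2010). If $A_j$ is the map (\ref{w}) at site $j$, then
$T_k(\theta)^{-1}T_k(\theta')$ is the product of the maps
$I+T_j(\theta)^{-1}(A_j(\theta')-A_j(\theta))T_{j-1}(\theta)$. Therefore
\[
\|T_k(\theta')-T_k(\theta)\|\le\|T_k(\theta)\|
\Big\{\exp\Big(C|\theta'-\theta|\sum_{j<n}\|T_j(\theta)\|^2\Big)-1\Big\}.
\]
Applied twice, this bounds the Lipschitz constant of $Q_n$ on a bounded
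interval of values of $\lambda$ in terms of the norm of $Q_n(0,\cdot)$. So
$(Q_n)$ is tight.

\medskip

\emph{Step 2: martingale approximation.} Fix a rational $\eps\in(0,1)$. Lemma
\ref{dec} gives a set $\Theta_\eps$ and a decomposition
\[
X_k=Y_k+W_k,\qquad Y_k=D_k+G_{k-1}-zG_k\quad(\theta\in\Theta_\eps),
\]
together with functions $\gamma_\eps,\tau_\eps$. On $\Theta_\eps$ define
\[
S_k=u_0+\sum_{j\le k}\Big(-\frac{ica_j}{\sqrt n}D_jb_{j-1}
+\frac{\gamma_\eps a_j^2}{n}u_{j-1}\Big),\qquad
R_k=-\frac{ic(\theta_\lambda)}{\sqrt n}\sum_{j\le k}a_jW_jb_{j-1}.
\]
Since $G$ is bounded and $a$ has bounded variation, summation by parts gives
\[
\sum_{j\le k}a_j(G_{j-1}-zG_j)b_{j-1}
=\sum_{j\le k}a_jG_j(b_j-zb_{j-1})+O(\max_j|u_j|).
\]
We sum (\ref{du}) and insert this identity and (\ref{db}). The result is
\begin{equation}
u_k-S_k-R_k=\frac1n\sum_{j\le k}a_j^2\big(\xi_ju_{j-1}+\xi_j'\zeta_j\bar u_{j-1}\big)+r_k,
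\label{rest}
\end{equation}
where
\begin{gather*}
\xi_j=c^2(\tfrac12X_j^2+zG_jX_j)-\gamma_\eps,\qquad
\xi_j'=-c^2(X_j^2+2zG_jX_j),\\
|r_k|\le\frac{C_\eps}{\sqrt n}\max_j|u_j|
+C_\eps\big(\max_j|v_j|+n^{-1/2}\big)\frac1n\sum_j(1+X_j^2)|u_{j-1}| .
\end{gather*}
By (\ref{apriori}), $\max_k|r_k|\to0$ in measure. In the sum in (\ref{rest}) we
may replace $u_{j-1}$ by $u_{(j-1)'}$, by (\ref{step}) with
$\pi_k=(1+X_{k+1}^2)/n$. On each of the $N$ blocks the averages of
$a_j^2\xi_j$ tend to $0$, because $E\xi_0=0$, and those of
$a_j^2\xi_j'\zeta_j$ tend to $0$ by Lemma \ref{osc}. By Fubini's theorem these
limits hold, with probability one, for almost every $\theta$. Thus
$\max_k|u_k-S_k-R_k|\to0$ in measure.

By (\ref{B}), $\|R_k\|_*^2\le C\eps+o(1)$, with $C$ independent of $\eps$, and
$R$ satisfies the second bound in (\ref{apriori}). Consequently
$S(t)=S_{\lfloor nt\rfloor}$ is tight in $L_2(\mathfrak m)$, and
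\begin{equation}
1_{\Theta_\eps}\|u-S\|_{L_2(\mathfrak m)}\to0\quad\text{in measure, as }n\to\infty
\text{ and then }\eps\to0. \label{close}
\end{equation}

\medskip

\emph{Step 3: the martingale problem.} Take finitely many pairs
$(\lambda_\alpha,w_0^\alpha)$, $\alpha\le d$, and let $u,S,b$ now denote the
corresponding vectors. For real $F\in C_c^\infty(\mathbb C^d)$ put
\[
\mathcal L_t[u]F=a(t)^2\Big\{2\re\Big(\gamma\sum_\alpha u^\alpha\partial_\alpha F\Big)
+\frac\tau4\sum_{\alpha,\alpha'}e^{-i(\lambda_\alpha-\lambda_{\alpha'})t}\,
\bar u^\alpha u^{\alpha'}\partial_\alpha\bar\partial_{\alpha'}F\Big\}.
\]
Define $\mathcal L^\eps$ in the same way with $\gamma_\eps,\tau_\eps$. Fix
rational $\delta\le s<t\le1$, and let $k_1=\lfloor ns\rfloor$ and
$k_2=\lfloor nt\rfloor$. Let $g_n(\theta)\in[-1,1]$ be $\cF_{k_1}$-measurable and
vanish where $|\gamma(\theta)|$ exceeds a fixed number $\Lambda$. We claim that,
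almost surely,
\begin{equation}
\int_\Theta g_n\Big\{F(u(t))-F(u(s))-\int_s^t\mathcal L_r[u(r)]F(u(r))\,dr\Big\}d\theta\to0 .
\label{mp}
\end{equation}

Fix an integer $K$. Let $\sigma=\sigma(\theta)$ be the first $k\le n$ at which
$|u_k|>n^{1/3}$ or $\sum_{j\le k}|u_j|^2>Kn$, and $\sigma=\infty$ if there is
none. By (\ref{apriori}), the measure of $\{\sigma\le n\}$ tends to $0$ as
$n\to\infty$ and then $K\to\infty$. On $\Theta_\eps$, Taylor's formula gives
\begin{equation}
F(S_{k_2\wedge\sigma})-F(S_{k_1\wedge\sigma})
=M_n+\int_s^t1_{\{nr<\sigma\}}\mathcal L_r^\eps[u(r)]F(S(r))\,dr+e_n,
\label{taylor}
\end{equation}
where
\[
M_n=\frac{2c}{\sqrt n}\im\sum_{k_1<k\le k_2\wedge\sigma}\ \sum_\alpha
a_kD_k\,\partial_\alpha F(S_{k-1})\,b_{k-1}^\alpha ,
\]
and $e_n$ is uniformly bounded and tends to $0$ in measure. To see the last
assertion, note that $|S_k-S_{k-1}|\le C_\eps|u_{k-1}|/\sqrt n$. So the second
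order terms have a bounded sum, and the third order terms contribute
$O(n^{-1/6})$. The second order terms contain the bounded factors
\[
c^2a_k^2|D_k|^2\zeta_k^\alpha\bar\zeta_k^{\alpha'}\qquad\text{and}\qquad
c^2a_k^2D_k^2\zeta_k^\alpha\zeta_k^{\alpha'}.
\]
By (\ref{gauge}), the ergodic theorem and Lemma \ref{osc}, as functions of
$r=k/n$ they converge weak-$*$ to
$\frac14\tau_\eps a^2e^{-i(\lambda_\alpha-\lambda_{\alpha'})r}$ and to $0$,
respectively. Such convergence is uniform on compact subsets of $L_1[0,1]$.
The functions which multiply these factors are tight in $L_1[0,1]$, because $u$
and $S$ are tight in $L_2$. This proves the assertion about $e_n$.

The main point is that $\int_{\Theta_\eps}g_nM_n\,d\theta\to0$ almost surely. By
Lemma \ref{dec}, $D_k=\sum_{j<L}z^jD_{k,j}$, where the $D_{k,j}$ are bounded
martingale differences in $k$ which do not depend on $\theta$. It suffices to
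treat, for each $j$ and $\alpha$, the martingale
\begin{equation}
\frac1{\sqrt n}\sum_ka_kD_{k,j}\int_{\Theta_\eps}h_k\,d\theta,\qquad
h_k=cg_nz^j1_{\{k_1<k\le k_2\wedge\sigma\}}\partial_\alpha F(S_{k-1})b^\alpha_{k-1}.
\label{mart}
\end{equation}
For every $\theta$ we have $|h_k|\le Cn^{1/3}$ and $\sum_k|h_k|^2\le Cn$.
Moreover, by (\ref{db}) and the Cauchy--Schwarz inequality,
\[
\sum_k|h_{k+1}-zh_k|\le Cn^{1/3}+C\sum_{k\le n\wedge\sigma}
\Big(\big(|v_k|+\tfrac1n\big)|u_{k-1}|+\frac{|u_{k-1}|^2}{\sqrt n}\Big)\le C\sqrt n .
\]
So $\sum_k|h_{k+1}-zh_k|^2\le Cn^{5/6}$. Lemma \ref{diag}, with
$l=\lceil n^{1/18}\rceil$, now gives
\begin{equation}
\frac1n\sum_k\Big|\int_{\Theta_\eps}h_k\,d\theta\Big|^2\le Cn^{-1/18}. \label{qv}
\end{equation}
Here $C$ is not random, and (\ref{qv}) holds almost surely for large $n$. The
integrals in (\ref{mart}) are $\cF_{k-1}$-measurable. By Azuma's inequality with
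predictable bounds, the probability that (\ref{qv}) holds and (\ref{mart})
exceeds $x$ in modulus is at most $4\exp(-x^2n^{1/18}/C)$. The Borel--Cantelli
lemma shows that (\ref{mart}) tends to $0$ almost surely.

We multiply (\ref{taylor}) by $g_n$ and integrate over $\Theta_\eps$. Where
$g_n\neq0$, the integral in (\ref{taylor}) is bounded by $C(1+K)$, uniformly in
$\eps$. Replacing $\mathcal L^\eps[u]F(S)$ by $\mathcal L[u]F(u)$ changes it by
at most
\[
C\int_0^1\big(\eps+\min(1,|u-S|)\big)(1+|u|^2)\,dr .
\]
By (\ref{close}) and the tightness of $u$ in $L_2$, this tends to $0$ in measure
as $n\to\infty$ and then $\eps\to0$. After the replacement the integral is
bounded independently of $K$, since $F$ has compact support. Now use
(\ref{close}) at the times $s$ and $t$, and let $K\to\infty$. This proves
(\ref{mp}).

\medskip

\emph{Step 4: the limit.} Apply (\ref{mp}) to a countable dense family of
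functions $F$, to all rational $s,t$, and to
$g_n=1_{\{|\gamma|\le\Lambda\}}\,g(\theta,\eta_n,u(s_1),\dots,u(s_q))$. Here
$\Lambda$ is an integer, the $s_j\le s$ are rational, and $g$ runs over a
countable determining family of continuous functions. In a limit point,
$u(\cdot)$ is constant on $[0,\delta]$ and is continuous in probability, by
(\ref{apriori}). By (\ref{mp}) it solves the martingale problem of
\[
du^\alpha=\gamma a^2u^\alpha dt+\tfrac12\sqrt\tau\,a\,e^{-i\lambda_\alpha t}\,\bar u^\alpha dZ,
\]
for a filtration in which $(\theta,\eta)$ is known at time $0$. For a linear
equation with bounded coefficients, a measurable solution of the martingale
problem on $C_c^\infty$ has a continuous modification, whose law is that of the
strong solution (Ethier and Kurtz, 1986, Section 5.3). Finally,
$e^{i\lambda_\alpha t/2}u^\alpha$ solves (\ref{Q}). \ $\square$

\bigskip

\textbf{Differences of phases}

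\bigskip

We return to a general profile $a$ and to the Dirichlet solution. Put
\[
\Psi_{n,t}(\lambda)=\varphi_{\lfloor nt\rfloor}(\theta_\lambda)-\varphi_{\lfloor nt\rfloor}(\theta).
\]
With Section 4 in view, we also follow the amplitudes. Fix a rational
$\delta_0\in(0,1)$. Let $p_n(\theta)$ be the probability measure which gives the
points $k/n\in(\delta_0,1]$ masses proportional to $\psi_k^2$. Let $p(\lambda)$
be the probability measure on $[\delta_0,1]$ with density proportional to
$e^{\rho_t(\lambda)}$. Denote by $\mathcal P$ the compact space of probability
measures on $[0,1]$, and put
\[
x_n(\theta)=\big(\Psi_{n,1}(\lambda),p_n(\theta_\lambda)\big)_{\lambda\in\mathbb R}
\in C(\mathbb R;\mathbb R\times\mathcal P).
\]
Let $\nu_\theta$ be the law of $(\Psi_1(\lambda),p(\lambda))_\lambda$ for
$\tau=\tau(\theta)$. We show that, almost surely,
\begin{equation}
\text{the law of }(\theta,x_n(\theta))\text{ converges to }
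|\Theta|^{-1}d\theta\,\nu_\theta(dx). \label{base}
\end{equation}

Take a rational $\delta\in(0,\delta_0]$ and $m=\lfloor\delta n\rfloor$. By
(\ref{var}),
\begin{equation}
\int_\Theta|\Psi_{n,\delta}(\lambda)|\,d\theta\le\pi|\lambda|\delta+o(1). \label{init}
\end{equation}
Apply Proposition \ref{prop} to the profile $a1_{(\delta,1]}$ and to
\[
\eta_n=\big(\omega_n,(\Psi_{n,\delta}(\lambda))_{\lambda\in\mathbb Q}\big),\qquad
\omega_n=e^{-im\theta}w_m(\theta)/|w_m(\theta)| .
\]
The sequence $(\eta_n)$ is tight by (\ref{init}). For $t\ge\delta$, up to a
positive factor which does not depend on $t$,
\begin{equation}
w_{\lfloor nt\rfloor}(\theta_\lambda)=e^{i\Phi_{\lfloor nt\rfloor}(\theta)}\,
Q_n(\lambda,t)\big(\omega_ne^{i\phi/2}\big),\qquad
\phi=\Psi_{n,\delta}(\lambda)-\lambda\frac{m+1}n . \label{repr}
\end{equation}
Here $\Phi$ and $Q_n$ belong to the truncated profile.

The function $(\lambda',\phi')\mapsto Q_n(\lambda',t)(\omega_ne^{i\phi'/2})$ does
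not vanish on the plane. Twice the increment of its argument between $(0,0)$
and $(\lambda,\phi)$ is $\Psi_{n,t}(\lambda)-\lambda/n$, and it is a continuous
function of $(Q_n,\omega_n,\phi)$ when $t$ is rational. Next,
$2\psi_k^2\sin^2\theta_\lambda=|w_k|^2-\re w_k^2$. By Lemma \ref{osc},
$e^{2i\Phi_{\lfloor nt\rfloor}}$ tends weak-$*$ to $0$, and the other factor in
(\ref{repr}) is tight in $L_2$. So the term $\re w_k^2$ does not contribute to
the limit of $p_n$.

Consider a limit point, with $\eta=(\omega,(\eta(\lambda))_\lambda)$. The second
factor in (\ref{repr}) becomes the solution $u^\lambda$ of (\ref{Q}) with
$u_\delta^\lambda=\omega e^{i\eta(\lambda)/2}$, where $Z$ is independent of
$(\theta,\eta)$. Since $Q^\theta$ is jointly continuous in $(\lambda,t)$, the
limit of $\Psi_{n,t}(\lambda)$ is the determination $\Psi^*_t(\lambda)$ of
$2\arg(u^\lambda_t/u^0_t)$ which is continuous in $t$ and equals
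$\eta(\lambda)$ at time $\delta$. By It\^o's formula,
\[
d\log u^\lambda=\big(\tfrac i2\lambda+\gamma a^2\big)dt
+\tfrac12\sqrt\tau\,a\,e^{-i\Psi^*(\lambda)}d\tilde Z,\qquad
d\tilde Z=(\bar u^0/u^0)\,dZ .
\]
Thus $\Psi^*$ and $\log|u_t^\lambda/u_1^\lambda|^2$ solve (\ref{psi}) and
(\ref{rho}) on $[\delta,1]$, driven by a Brownian motion $\tilde Z$ independent
of $(\theta,\eta)$. By (\ref{init}), $E|\eta(\lambda)|\le C|\lambda|\delta$. We
now use (\ref{stab}) and let $\delta\to0$. It follows that $\theta$,
$\Psi_{n,t}(\lambda)$ and $p_n(\theta_\lambda)$, for rational $t>0$ and rational
$\lambda$, converge jointly in law to $\theta$, $\Psi_t(\lambda)$ and
$p(\lambda)$.

By (\ref{var}), $\Psi_{n,t}(\lambda)+C\lambda/n$ is nondecreasing in $\lambda$,
and its limit is continuous by (\ref{ac}). So $\Psi_{n,t}$ is tight in
$C(\mathbb R)$. This fact for $t=\delta_0$, combined with (\ref{repr}) for
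$\delta=\delta_0$, shows that $\lambda\mapsto p_n(\theta_\lambda)$ is tight as
well. Hence (\ref{base}) holds.

\bigskip

\textbf{The phase at the boundary}

\bigskip

Let $\vartheta_n(\theta)=\varphi_n(\theta)$ modulo $2\pi$. Consider the continuous
map
\[
\mathsf T(\Psi,p,\vartheta)=\big(\Psi(1+\cdot)-\Psi(1),\ p(1+\cdot),\ \vartheta+\Psi(1)\big).
\]
It sends $(x_n,\vartheta_n)(\theta)$ to $(x_n,\vartheta_n)(\theta+1/(2n))$. The
shift by $1/(2n)$ changes the law of $\theta$ by $O(1/n)$ in total variation.
So, in any limit point of the laws of $(\theta,x_n,\vartheta_n)$, the
conditional law $\mu_\theta'$ given $\theta$ is $\mathsf T$-invariant for almost
every $\theta$. By (\ref{base}), its first marginal is $\nu_\theta$.

We now use an argument of Furstenberg (1961). Let $\mu_\theta$ be the product
of $\nu_\theta$ and the uniform law on the circle. The rotations of
$\vartheta$ commute with $\mathsf T$. So the rotated copies of $\mu_\theta'$ are
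invariant, and their average is $\mu_\theta$. By Lemma \ref{erg}, $\mu_\theta$ is
ergodic. Therefore almost all these copies equal $\mu_\theta$, and then
$\mu_\theta'=\mu_\theta$. We have proved that, almost surely,
\begin{equation}
\text{the law of }(\theta,x_n,\vartheta_n)\text{ converges to }
|\Theta|^{-1}d\theta\,\mu_\theta . \label{full}
\end{equation}
On bounded sets, $\Xi_n(\theta)$ consists of the points where
$\vartheta_n+\Psi_{n,1}$ meets $2\pi\mathbb Z$, and each level is met at most
once. The limit $\Psi_1$ is strictly increasing. Hence (\ref{full}) implies the
theorem. \ $\square$

\bigskip

\textbf{Proof of Corollary \ref{fixed}.} Let primes refer to an independent copy
of $(X_k)$. Fix a realization of the copy for which (\ref{base}) holds, and add
$x_n'(\theta)$ to the coordinates of $\eta_n$. The proof of (\ref{base}) then
shows that, given $\theta$, the limit law of $(x_n,x_n')$ is
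$\nu_\theta\otimes\nu_\theta$. If $\tau(\theta)>0$, then $\mu_\theta$ is mixing
by Lemma \ref{erg}, so $\mu_\theta\otimes\mu_\theta$ is ergodic. The argument
leading to (\ref{full}), with rotations of both phases, shows that
$\Xi_n(\theta)$ and $\Xi_n'(\theta)$ are conditionally independent in the limit.
Thus, with $\bar F(\theta)=EF(\Xi_{\tau(\theta),a})$,
\[
\int_{\Theta\cap\{\tau>0\}}\big(F(\Xi_n(\theta))-\bar F(\theta)\big)
\big(F(\Xi_n'(\theta))-\bar F(\theta)\big)\,d\theta\to0\quad\text{a.s.}
\]
The expectation of the integrand is $(EF(\Xi_n(\theta))-\bar F(\theta))^2$.
\ $\square$

\section{The shape of the eigenvectors}

Let $p_{n,j}\in\mathcal P$ give the point $k/n$ the mass $\psi_k^2$, where $\psi$
is the unit eigenvector with eigenvalue $2\cos\theta_{n,j}$.

\begin{theorem}
\label{shape}Assume (\ref{reg}) and (\ref{pot}). Let $\theta$ be uniform on
$(0,\pi)$, let $U$ be uniform on $(0,1)$, and let $B$ be a standard two-sided
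Brownian motion, all independent. Let $p$ be the probability measure on $(0,1]$
with density proportional to
\[
\exp\Big(\frac{B(V_t)}{\sqrt2}-\frac{|V_t|}4\Big),\qquad
V_t=\tau(\theta)\int_U^ta(s)^2ds .
\]
With probability one, the measure which gives mass $1/n$ to each pair
$(\theta_{n,j},p_{n,j})$ converges weakly to the law of $(\theta,p)$.
\end{theorem}

In the vanishing model $V_t=\tau(t-U)$, and $p$ is the shape of Rifkind and
Vir\'ag (2018). In the decaying model $V_t=\tau\log(t/U)$, as in the continuum
result of Nakano (2022).

\bigskip

\textbf{Proof of Theorem \ref{shape}.} Let $F\ge0$ be continuous on
$\Theta\times\mathcal P$ and vanish near the endpoints of $\Theta$. A given
eigenvalue contributes to $\Xi_n(\theta)\cap(0,2\pi)$ when $\theta$ lies in an
interval of length $\pi/n$. Therefore
\[
\frac1n\sum_jF(\theta_{n,j},p_n(\theta_{n,j}))
=\frac1\pi\int_\Theta\ \sum_{\lambda\in\Xi_n(\theta)\cap(0,2\pi)}
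F(\theta,p_n(\theta_\lambda))\,d\theta+o(1).
\]
We apply (\ref{full}) and Fatou's lemma, and integrate out the uniform phase.
The lower limit of the left side is at least
\[
\frac1{2\pi^2}\int_\Theta E\int_0^{2\pi}F(\theta,p(\lambda))\,d\Psi_1(\lambda)\,d\theta
=\frac1\pi\int_\Theta\int_0^1E\big[F(\theta,p(0))e^{\rho_s(0)}\big]ds\,d\theta,
\]
where we used (\ref{ac}). The rest of the computation is that of Rifkind and
Vir\'ag. By Girsanov's theorem, the weight $e^{\rho_s}$ leaves the drift
$\tau a^2/4$ of $\rho$ unchanged before time $s$, and turns it into
$-\tau a^2/4$ after time $s$. Under this weight, $\rho_t-\rho_s$ is distributed
as $B(V_t)/\sqrt2-|V_t|/4$ with $U=s$, and $e^\rho$ is still integrable almost
surely.

The lower bound is therefore $EF(\theta,p^{\delta_0})$, where $p^{\delta_0}$ is
$p$ conditioned on $[\delta_0,1]$. It holds for every $\Theta$ with rational
endpoints. The limit is a probability measure, and the empirical measures have
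mass at most $1$. So the lower bounds imply weak convergence. Finally, the
eigenvectors are orthonormal, and so
$n^{-1}\sum_jp_{n,j}[0,\delta_0]\le\delta_0$. We conclude by letting
$\delta_0\to0$. \ $\square$

\section{Examples}

\textbf{Potentials read along an orbit}

\bigskip

Let $T$ be a $K$-automorphism, for instance a hyperbolic automorphism of the
torus. Let $g$ be a nonconstant measurable function with finitely many values,
and let $X_k=g\circ T^k$. By the theorem of Rokhlin and Sinai (1961), the
natural filtration has a trivial remote past, so (\ref{reg}) holds. Since $X_0$
is not a function of its past, its linear prediction error is positive, and
$f>0$ almost everywhere by the Szeg\H{o}--Kolmogorov formula.

\begin{corollary}
For almost every $x$, the operators with potential $g(T^kx)/\sqrt k$ have
$\mathrm{Sine}_{\beta(\theta)}$ statistics in the sense of Theorem \ref{main},
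where $\beta(\theta)=4\sin^2\theta/(\pi f(2\theta))$ is positive and finite
almost everywhere.
\end{corollary}

In particular, $g$ may be the indicator of an arbitrary measurable set of
measure strictly between $0$ and $1$. One may also add to $X_k$ an independent
quasi-periodic sequence. If we include its phase in $\cF_{-\infty}$, then
(\ref{reg}) still holds and $f$ is unchanged, so the limits are the same.

\bigskip

\textbf{Linear processes and Markov chains}

\bigskip

By the zero-one law, (\ref{reg}) holds for every square integrable causal
function of an i.i.d.\ sequence. Here are two other classes.

\begin{example}
(Linear process) Let $(\xi_k)$ be stationary ergodic martingale differences
with variance $1$, and let $X_k=\sum_{j\ge0}c_j\xi_{k-j}$ with
$\sum c_j^2<\infty$. Theorems \ref{main} and \ref{shape} hold with
$\tau(\theta)=|\sum_jc_je^{2ij\theta}|^2/\sin^2\theta$.
\end{example}

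For fractionally integrated noise of order $d<1/2$, the decaying model has
$\beta(\theta)=2(2\sin\theta)^{2+2d}$. When $d>0$, the normalized partial sums
$n^{-1/2}\sum_{k\le n}X_k$ have unbounded variance. For
$X_k=\sqrt{2/\beta}\,(\xi_k-\xi_{k-1})$ the limit is the same
$\mathrm{Sine}_\beta$ throughout the spectrum. Thus the potential
$(\xi_k-\xi_{k-1})/\sqrt k$ produces the sine kernel process.

\begin{example}
(Markov chain) Let $(\xi_k)$ be a stationary positive Harris recurrent chain,
and let $X_k=g(\xi_k)$ be square integrable. Then $E(X_k|\cF_{-\infty})$ is
periodic in $k$, and Theorems \ref{main} and \ref{shape} hold, however slowly
the chain converges.
\end{example}

\section{Supplementary results}

The first lemma is deterministic. Its first inequality is a bound of the type
proved by Deift and Killip (1999). The second plays the role which the
orthogonality relations for Bernstein--Szeg\H{o} weights play on the unit circle
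(see Simon, 2005). Our phase $\Phi_k$ is not linear in $\theta$, so we prove it
by a spectral averaging argument in the complex plane.

\begin{lemma}
\label{bessel}Let $\Theta\subset(0,\pi)$ be compact and $K>0$. There are $v_*>0$
and $C$ with the following property. If $\max_k|v_k|\le v_*$ and
$\sum_kv_k^2\le K$, then, for $|w_0|=1$ and all complex numbers $g_k$,
\[
\int_\Theta\log\|T_n\|\,d\theta\le C,\qquad
\int_\Theta\Big|\sum_{k=0}^ng_ke^{-i\Phi_k}\bar w_k\Big|^2\frac{d\theta}{\|T_n\|^2}
\le C\sum_{k=0}^n|g_k|^2 .
\]
\end{lemma}

Proof. We identify $T_k$ with the complex matrix which maps $(w_0,\bar w_0)$ to
$(w_k,\bar w_k)$. Let $\mathcal D=\{|\theta-\pi/2|\le r,\ \im\theta\ge0\}$, where
$r<\pi/2$ and $\Theta$ lies inside the open diameter. Fix an interior point
$\theta_*$ of $\mathcal D$. By the Poisson formula, a continuous function
$H\ge0$ on $\mathcal D$, harmonic inside, satisfies
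\begin{equation}
\int_\Theta H\,d\theta\le CH(\theta_*). \label{harm}
\end{equation}
For $\theta\in\mathcal D$, and a constant $\kappa$ chosen below, let
\[
L_k=e^{-i\kappa\theta v_k^2}\exp(iy_k\mathsf N)
\begin{pmatrix}e^{2i\theta}&0\\0&1\end{pmatrix},\qquad
\mathsf N=\begin{pmatrix}2&-1\\1&0\end{pmatrix}.
\]
Since $(\mathsf N-I)^2=0$, relation (\ref{w}) gives
\[
P_k:=L_k\cdots L_1=e^{-i\kappa\theta s_k}e^{i\Phi_k}T_k,\qquad s_k=v_1^2+\dots+v_k^2 .
\]
Put $[x]=|x_1|^2-|x_2|^2$ and $h=\im\theta$. We claim that
\begin{equation}
[L_kx]\le[x]-\tfrac h8|x_1|^2 . \label{diss}
\end{equation}
The diagonal factor lowers $[x]$ by $(1-e^{-4h})|x_1|^2\ge\frac h2|x_1|^2$. The
matrix $\operatorname{diag}(1,-1)\mathsf N$ is Hermitian, and its lower right
entry is $0$. So $\exp(iy\mathsf N)$ preserves $[x]$ for real $y$, and for small
complex $y$ it changes $[x]$ by at most
\[
C|\im y|\,(|x_1|^2+|x_1||x_2|)+C|\im y|^2|x|^2 .
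\]
We have $|\im y_k|\le Ch|v_k|$. Hence, for $\kappa$ large and then $v_*$ small,
\[
[L_kx]\le e^{2\kappa hv_k^2}\Big\{\big(1-\tfrac h4\big)|x_1|^2-(1-\kappa hv_k^2)|x_2|^2\Big\},
\]
and (\ref{diss}) follows.

Let $e_1,e_2$ be the standard basis, and write $P_ke_2=q_k(r_ke_1+e_2)$. By
(\ref{diss}), $|q_k|\ge1$ and $|r_k|\le1$ on $\mathcal D$. The lower right entry
of $L_k$ is $1+O(v_k^2)$. So, at $\theta_*$,
\[
|r_k|\le e^{-2\im\theta_*}|r_{k-1}|+C|v_k|,\qquad
\log|q_k/q_{k-1}|\le C(|v_kr_{k-1}|+v_k^2).
\]
The first relation gives $\sum|r_k|^2\le CK$, and the second then gives
$\log|q_n(\theta_*)|\le CK$. For real $\theta$ we have $\|T_n\|\le2|q_n|$. So
(\ref{harm}), applied to $\log|q_n|$, proves the first inequality.

For the second one, define vectors by $x^0=g_0e_1+\xi e_2$ and
$x^k=L_kx^{k-1}+g_ke_1$. Then
\begin{equation}
P_n^{-1}x^n-\xi e_2=\sum_kg_kP_k^{-1}e_1 . \label{duh}
\end{equation}
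Since $q_n\ne0$, there is a unique analytic $\xi=\xi(\theta)$ for which
$x^n_2=0$. We have
$[x^k]=[L_kx^{k-1}]+2\re(\bar g_kx_1^k)-|g_k|^2$, and similarly for $k=0$.
Summing and using (\ref{diss}), we get
\[
|x_1^n|^2+|\xi|^2+\frac h8\sum_{k<n}|x_1^k|^2\le H:=2\re\sum_{k=0}^n\bar g_kx_1^k .
\]
Thus $H$ is harmonic and nonnegative. At $\theta_*$, the same relation and the
Cauchy--Schwarz inequality give $H(\theta_*)\le C\sum|g_k|^2$.

For real $\theta$, the left side of (\ref{duh}) has squared norm at most
$2\|T_n\|^2H$. Also, $P_k^{-1}e_1$ is
$e^{i\kappa\theta s_k}e^{-i\Phi_k}$ times the vector
$((T_k)_{22},-(T_k)_{21})$, while $\bar w_k=(T_k)_{21}w_0+(T_k)_{22}\bar w_0$. So
(\ref{harm}) proves the second inequality with $g_ke^{i\kappa\theta s_k}$ in
place of $g_k$ on the left. To remove this factor, write
\[
g_k=\sum_{j\ge0}\frac{(-i\kappa\theta)^j}{j!}\,(g_ks_k^j)\,e^{i\kappa\theta s_k},
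\]
and use $s_k\le K$ and the triangle inequality. \ $\square$

\bigskip

The next lemma is a rotated form of the decomposition of Gordin (1969). The
martingale differences are those of Peligrad and Wu (2010), truncated to
finitely many projections as in Peligrad and Zhang (2019).

\begin{lemma}
\label{dec}Assume (\ref{reg}) and let $\eps>0$. We can write $X_k=Y_k+W_k$, with
$Y,W$ real, stationary and adapted and $EW_0^2\le\eps$, so that the following
holds on a set $\Theta_\eps\subset\Theta$ with
$|\Theta\setminus\Theta_\eps|\le\eps$. We have
\[
Y_k=D_k+G_{k-1}-zG_k,\qquad D_k=\sum_{0\le j<L}z^jD_{k,j},
\]
where $G=G(\theta)$ is stationary, adapted and uniformly bounded, and each
$(D_{k,j})_k$ is a bounded stationary martingale difference sequence which
does not depend on $\theta$. Moreover,
\[
\gamma_\eps=c^2\big(\tfrac12EX_0^2+zE(G_0X_0)\big)\quad\text{and}\quad
\tau_\eps=4c^2E|D_0|^2
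\]
satisfy $|\gamma_\eps-\gamma|+|\tau_\eps-\tau|\le\eps$.
\end{lemma}

Proof. Let $X_k''=E(X_k|\cF_{-\infty})$ and $X'=X-X''$. Let $\hat X',\hat X''$ be
their truncations at a high level. Put
$Y_k'=\hat X_k'-E(\hat X_k'|\cF_{k-L})$. By the reverse martingale theorem, $Y'$
is as close to $X'$ in $L_2$ as we wish. It has the required decomposition,
with
\[
G_k'=\sum_{1\le j<L}z^{j-1}E(Y'_{k+j}|\cF_k),\qquad
D_{k,j}=E(Y'_{k+j}|\cF_k)-E(Y'_{k+j}|\cF_{k-1}).
\]
By (\ref{reg}), there is a smooth even function
$\chi(x)=\sum_j\chi_je^{ijx}$, with values in $[0,1]$, whose support has small
Lebesgue measure and which equals $1$ on most of the spectral mass of $X''$.
Then $Y_k''=\sum_j\chi_j\hat X''_{k+j}$ is close to $X''$ in $L_2$. For $2\theta$
outside the support of $\chi$, let $G''$ be obtained from $\hat X''$ by the
filter with the smooth symbol $e^{ix}\chi(x)/(1-ze^{ix})$. Then
$Y_k''=G''_{k-1}-zG_k''$. The sequence $G''$ is $\cF_{-\infty}$-measurable, and it
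is bounded uniformly on compact sets of such $\theta$. Take $Y=Y'+Y''$ and
$G=G'+G''$.

We have $G_0=\lim_{r\uparrow1}\sum_{j\ge1}(rz)^{j-1}E(Y_j|\cF_0)$ in $L_2$. Hence
$\frac12E(Y_0A_0)+zE(G_0A_0)=\mathcal C_{Y,A}$ for $A=X$ and $A=Y$. Taking second
moments in $D_0+G_{-1}=Y_0+zG_0$ gives $E|D_0|^2=2\re\mathcal C_{Y,Y}$. Therefore
\[
\gamma_\eps-\gamma=c^2\big(\tfrac12E(W_0X_0)-\mathcal C_{W,X}\big),\qquad
\tau-\tau_\eps=8c^2\re(\mathcal C_{W,X}+\mathcal C_{Y,W}).
\]
By (\ref{weak}), both are small outside a set of small measure when $\|W_0\|_2$
is small enough. \ $\square$

\begin{lemma}
\label{osc}Let $\zeta_k$ be as in the proof of Proposition \ref{prop}. For all
$\theta$ outside a countable set, every integrable stationary sequence
$(\xi_j)$, every function $g$ of bounded variation and $q\in\{1,2\}$,
\[
\max_{k\le n}\Big|\frac1n\sum_{j\le k}g(j/n)\xi_j\zeta_j^q\Big|\to0\quad\text{a.s.}
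\]
\end{lemma}

Proof. Exclude the values of $\theta$ for which $z$ or $z^2$ is an eigenvalue of
$\mathsf S$. By Abel summation we may take $g=1$. Since $\max_j|v_j|\to0$, we
have $\max_j|\zeta_{j+1}-z\zeta_j|\to0$. Average the sum over $l$ consecutive
shifts of the index and apply the ergodic theorem. The upper limit is then at
most $E|l^{-1}\sum_{j<l}z^{qj}\xi_j|$. This tends to $0$ as $l\to\infty$, by the
mean ergodic theorem. \ $\square$

\begin{lemma}
\label{diag}Let $(h_k)_{k\in\mathbb Z}$ be functions in $L_2(0,\pi)$, only
finitely many of them nonzero. For every integer $l\ge1$,
\[
\sum_k\Big|\int h_k\,d\theta\Big|^2\le\frac{2\pi}l\sum_k\|h_k\|_2^2
+2\pi l^2\sum_k\|h_{k+1}-zh_k\|_2^2 .
\]
\end{lemma}

Proof. For $0\le j<l$ we have
\[
\Big|\int h_{k+j}\,d\theta\Big|^2\le2\Big|\int z^jh_k\,d\theta\Big|^2+2\pi\|h_{k+j}-z^jh_k\|_2^2 .
\]
Sum over $k$ and average over $j$. Use Bessel's inequality for the functions
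$z^j$ in the first term, and telescope the second. \ $\square$

\bigskip

The last lemma concerns the limit only. The asymptotic independence of phases
at distant values of $\lambda$ also underlies the central limit theorem for
$\mathrm{Sch}_\tau$ in Kritchevski, Valk\'o and Vir\'ag (2012).

\begin{lemma}
\label{erg}For every $\tau\ge0$, the law of $(\Psi_1,p,\vartheta)$ is invariant
and ergodic under $\mathsf T$. It is mixing if $\tau>0$ and
$\int_0^1a^2dt=\infty$.
\end{lemma}

Proof. The pair $(\Psi_1,p)$ is a measurable function $x[Z]$ of $Z$. Let
$dZ^s=e^{-i\Psi_t(s)}dZ$, which is again a Brownian motion. The process
$\Psi_t(s+\lambda)-\Psi_t(s)$ solves (\ref{psi}) driven by $Z^s$, and its $L_1$
norm at time $\delta$ is $|\lambda|\delta$. By (\ref{stab}),
\[
\mathsf T^s(x[Z],\vartheta)=(x[Z^s],\vartheta+\Psi_1(s)),
\]
which proves invariance. For an integer $j$ and a square integrable functional
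$\Gamma$, put
\[
r_s=E\big[\Gamma(Z^s)\overline{\Gamma(Z)}\,e^{ij\Psi_1(s)}\big].
\]
By Fourier expansion in $\vartheta$, it suffices to show that $r_s$ tends to
$|E\Gamma|^2$ for $j=0$ and to $0$ for $j\ne0$. For ergodicity, Ces\`aro
convergence is enough. By density, we may assume that $\Gamma$ depends only on
the increments after some time $\delta_1>0$.

For $0<\delta\le\delta_1$ let $J_t[Z]=\sqrt\tau\im\int_\delta^ta\,dZ$. Then
\[
\Psi_t(s)=\Psi_\delta(s)+s(t-\delta)+J_t[Z^s]-J_t[Z].
\]
The last two terms are tight in $C[\delta,1]$. By the Riemann--Lebesgue lemma,
the covariation $\int_\delta^te^{-i\Psi_r(s)}dr$ of $Z^s$ and $\bar Z$ tends to
$0$ in probability as $s\to\infty$. The covariation of $Z^s$ and $Z$ is $0$.
Hence, for square integrable functionals $\Gamma_1,\Gamma_2$ of the increments
after $\delta$,
\[
E\big[\Gamma_1(Z^s)\overline{\Gamma_2(Z)}\ \big|\ Z_r,\ r\le\delta\big]
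\to E\Gamma_1\,\overline{E\Gamma_2}\quad\text{in }L_1 .
\]
Indeed, for imaginary exponentials of linear combinations of increments this
follows from the exponential martingale. It extends by density, because $Z$
and $Z^s$ have a fixed law. We obtain
\[
r_s=e^{ijs(1-\delta)}\,Ee^{ij\Psi_\delta(s)}\,\big|E(\Gamma e^{ijJ_1})\big|^2+o(1).
\]
This settles the case $j=0$. Let $j\neq0$. The last factor is at most
\[
\|\Gamma\|_2^2\exp\Big(-\frac{j^2\tau}2\int_\delta^{\delta_1}a^2dt\Big).
\]
If $\tau>0$ and $\int_0^1a^2dt=\infty$, we let $\delta\to0$ and get $r_s\to0$.
Otherwise the computation is valid with $\delta=0$. Then $r_s$ is a constant
multiple of $e^{ijs}$, up to $o(1)$, and its Ces\`aro means over the integers
$s$ tend to $0$. \ $\square$

\end{document}
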